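\documentclass[12pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\p}{\partial}
\newcommand{\wh}{\widehat}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\OB}{\mathrm{OB}}
\newcommand{\Fr}{\mathrm{Fr}\,}
\newcommand{\Int}{\mathrm{Int}\,}
\title{A Thurston--Winkelnkemper theorem\\ in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study which open books of dimension $2n+1\geq7$ support contact structures, for pages built from handles of index at most $n$. The bundle tangent to the pages must admit a complex structure. We prove that this condition is always sufficient after a single Hopf plumbing, and that it is sufficient as it stands when the page is simply connected and has genus at least $6$. For instance, if $n$ is odd then every simple fibered knot with Milnor number at least $14$ supports a contact structure. The proof realizes prescribed mapping classes by compactly supported symplectomorphisms of suitably chosen Weinstein structures.
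\end{abstract}

\section{Open books and Weinstein domains}

Thurston and Winkelnkemper \cite{TW} proved that every open book on a closed oriented $3$-manifold supports a contact structure. This paper treats the corresponding question in dimension $2n+1\geq7$, for pages with handles of index at most $n$. We show that the evident homotopical obstruction is the only one after one Hopf plumbing, and that no plumbing is needed for simply connected pages of genus at least $6$ (Theorem \ref{thm:ob}). Both statements follow from realization theorems for mapping classes, see Sections \ref{sec:real} and \ref{sec:genus}. The cases which remain open are stated in Problem \ref{prob:small}.

\medskip
We assume throughout that $n\geq3$. An {\em almost Weinstein domain} $(V,J)$ is a compact connected almost complex $2n$-manifold which has a handle decomposition with indices at most $n$. Let $\Gamma(V)$ be the group of isotopy classes of diffeomorphisms equal to the identity near $\p V$. Let $\Gamma(V,J)$ be the subgroup of those $\varphi$ for which $\varphi^*J$ is homotopic to $J$ relative to $\p V$. It depends only on the homotopy class of $J$. Attaching a smoothly trivial cobordism to $V$ does not change these groups, and we identify them by extension by the identity.

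The {\em open book} $\OB(V,\varphi)$ is the union of $\p V\times D^2$ and the mapping torus of $\varphi\in\Gamma(V)$. It {\em supports} a contact structure if there is a contact form $\alpha$ which restricts to a positive contact form on the binding $\p V\times0$, and for which $d\alpha$ is a positive symplectic form on the open pages. The tangent spaces of the pages form a bundle over the mapping torus, which extends over $\p V\times D^2$ as the pull-back of $TV|_{\p V}$. We call the open book {\em almost contact} if this oriented {\em page bundle} admits a complex structure. Equivalently, $\varphi\in\Gamma(V,J)$ for some $J$.

Giroux \cite{Gi} showed that an open book supports a contact structure exactly when its monodromy is represented by a compactly supported symplectomorphism of a Liouville structure on the page. In particular it must be almost contact. Conversely, an almost contact manifold has a contact structure \cite{BEM}, and hence some supporting open book with Weinstein pages \cite{Gi,BHH}. This gives no control over the page or the monodromy.

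The difficulty lies in the compact support. Every $\varphi\in\Gamma(V,J)$ is isotopic to a symplectomorphism of the completion of a flexible Weinstein structure \cite{CE}, but this map acts at infinity by a contactomorphism. The familiar compactly supported examples are explicit ones, such as Dehn twists \cite{Se} and their reparametrizations \cite{DRE}.

We use the terminology of \cite{CE} and the following results. Contact manifolds in this list have dimension $2n-1\geq5$.

\begin{itemize}
\item[(H1)] {\em Existence} (\cite{El}, \cite[Theorem 13.1]{CE}). An almost complex cobordism with handles of index at most $n$, with a compatible contact structure on its possibly empty negative boundary, has a flexible Weinstein structure in the given homotopy class.

\item[(H2)] {\em Uniqueness} (\cite[Theorem 14.3]{CE}). Suppose that the symplectic forms of two flexible Weinstein structures on a domain are joined by a path $\eta_t$ of non-degenerate $2$-forms. Then the structures are joined by a Weinstein homotopy whose path of symplectic forms is homotopic to $\eta_t$ with fixed ends. (The path of functions of index at most $n$ required there exists by Cerf theory, see \cite[Chapter 9]{CE}.)

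\item[(H3)] {\em Loose Legendrians} (\cite{Mu}). Every formal Legendrian link is formally isotopic to a loose link, and formally isotopic loose links are Legendrian isotopic.

\item[(H4)] {\em Overtwisted structures} (\cite[Theorem 1.2]{BEM}). Let $A$ be a closed subset of $(Y,\xi)$ whose complement is connected and contains an overtwisted disc $D$. The inclusion of the space of contact structures equal to $\xi$ near $A\cup D$ into the corresponding space of almost contact structures is a weak homotopy equivalence.

\item[(H5)] {\em Surgery} (\cite[Theorem 1.1]{CMP}). Contact $(+1)$-surgery along a loose Legendrian sphere gives an overtwisted manifold.

\item[(H6)] {\em Flexible subdomains} (\cite[Theorem 1.5]{La1}). Every Weinstein domain is Weinstein homotopic to a flexible domain followed by a smoothly trivial cobordism with two handles, of indices $n-1$ and $n$.
\end{itemize}

We also use Moser's theorem \cite[Proposition 11.8]{CE}. A Liouville homotopy gives a family of symplectomorphisms of the completions, which at infinity cover the isotopy provided by Gray's theorem.

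\section{Stacked cobordisms}\label{sec:stack}

In this section a {\em cobordism} $C$ is a completed $2n$-dimensional Weinstein cobordism with a closed connected negative end $Y_0$. We require that its handles have index $n-1$ or $n$ and that $\pi_1(Y_0)\to\pi_1(C)$ is an isomorphism. Then the positive end $Y$ has the same fundamental group, and $H^1(C,Y_0)=0$. We write $H(\Lambda)$ for the cobordism with one $n$-handle attached along each sphere of a Legendrian link $\Lambda\subset Y_0$.

Denote by $SY=Y\times\R$ the symplectization, and by $Sg$ the lift to it of a contactomorphism $g$. The Liouville flow embeds $SY_0$ and $SY$ in $C$ as open subsets. The first one is the complement of the co-cores, and so is dense. A {\em truncation} of $C$ is a subset $C_{\leq c}:=C\setminus(Y\times(c,\infty))$. The {\em attaching locus} $\Sigma(C)\subset Y_0$ consists of the points whose trajectories converge to zeros of the Liouville field. It is compact and is a finite union of submanifolds of dimension at most $n-1$. Hence two attaching loci can be made disjoint by a small contact isotopy. If $g$ is the identity near $\Sigma(C)$, then $Sg$ extends to $C$ by the identity.

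Suppose that $C_1,\dots,C_k$ have negative end $Y_0$ and disjoint attaching loci. Gluing them along the common open subset $SY_0$ gives a cobordism $C_1*\dots*C_k$, in which all their handles are attached at once. This is the {\em stack} of Lazarev \cite{La2}. Each sub-stack is an open subset of it. If $Y$ is the positive end of $C$, we can also write
$$C*Z=C\cup_{SY}Z',$$
where $Z'$ consists of the handles of $Z$ attached along $\Sigma(Z)\subset Y_0\setminus\Sigma(C)\subset Y$. The next lemma is a version of \cite[Theorem 1.1]{La2}.

\begin{lemma}\label{lm:trivial}
If $Z$ is smoothly trivial, then so is $Z'$.
\end{lemma}
\begin{proof}
Since $\Sigma(C)$ has codimension at least $3$, the inclusions of $Y_0\setminus\Sigma(C)$ into $Y_0$ and $C$ induce isomorphisms on $\pi_1$. Hence so does its inclusion into $Y$. The handles of $Z$ are attached inside this subset. Therefore $\pi_1(Y)\to\pi_1(Z')$ is an isomorphism, and $(Z',Y)$ and $(Z,Y_0)$ have the same based chain complex over $\Z[\pi_1]$. The $s$-cobordism theorem applies.
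\end{proof}

Call an embedding between cobordisms with negative end $Y_0$, or between their truncations, {\em anchored} if it is the identity on $Y_0\times(-\infty,s]$ for some $s$. Because $H^1(C,Y_0)=0$, an isotopy of anchored symplectic embeddings of a truncation of $C$ extends to a compactly supported Hamiltonian isotopy of the target.

We say that a Weinstein homotopy is {\em supported over} $N\subset Y_0$ if it changes nothing near the negative end or on $S(Y_0\setminus N)$. The following lemma is due to Lazarev. We recall the argument from the proof of \cite[Theorem 1.5]{La1}, because we need to know that it is local and that it produces a stack.

\begin{lemma}\label{lm:split}
Let $N$ be a tubular neighborhood of a Legendrian sphere $\Lambda\subset Y_0$. There is a Weinstein homotopy supported over $N$ from $H(\Lambda)$ to a stack $H(A)*Z$, where $A$ is a loose Legendrian sphere in $N$ and $Z$ is smoothly trivial.
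\end{lemma}
\begin{proof}
In a ball in $N\setminus\Lambda$ create a cancelling pair, consisting of an $(n-1)$-handle $h$ and an $n$-handle with attaching sphere $F_0$. Let $N'$ be the result of the surgery of $N$ along $h$. Slide $\Lambda$ twice over $F_0$, with opposite orientations. As shown in \cite{La1}, using the front description of handle slides from \cite{CM}, the slides can be chosen so that the resulting sphere $\Lambda'$ is loose in $N'$. Its loose chart meets $F_0$.

The algebraic intersection number of $\Lambda'$ with the belt sphere of $h$ is zero. The complement of this belt sphere in $N'$ is the complement of an isotropic $(n-2)$-sphere in $N$, and so is simply connected. The Whitney trick therefore moves $\Lambda'$ smoothly off the belt sphere. By (H3), there is a compactly supported contact isotopy of $N'$ which takes $\Lambda'$ to a sphere $A$ that is loose in the complement of the belt sphere. Let $F$ be the image of $F_0$. The handle $h$ and the handle along $F$ form a cobordism $Z$. It is smoothly trivial because $F$ is isotopic to $F_0$, and its attaching locus is disjoint from $A$.
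\end{proof}

For the rest of the section fix a Legendrian sphere $\Lambda_a\subset Y_0$ and a small Reeb push-off $\Lambda_b$. Apply Lemma \ref{lm:split} in disjoint neighborhoods $N_a,N_b$ of these spheres, and set
$$E_a:=H(A_a)*Z_a,\qquad E_b:=H(A_b)*Z_b,\qquad A:=A_a\cup A_b,\qquad P:=E_a*E_b.$$

\begin{lemma}\label{lm:exchange}
\begin{enumerate}
\item[(i)] For every truncation $K$ of $E_a$ there is a compactly supported symplectomorphism $\tau$ of $P$ with $\tau(K)\subset E_b$.
\item[(ii)] In the positive end of $H(\Lambda_a)$, the sphere $\Lambda_b$ is Legendrian isotopic to the belt sphere.
\end{enumerate}
\end{lemma}
\begin{proof}
First consider $P^0:=H(\Lambda_a)*H(\Lambda_b)$. Two handles attached along parallel Legendrian spheres are two Lefschetz critical points with the same vanishing cycle, see \cite[Section 6]{GP}. The local model is
$$T^*S^n=\{z_1^2+\dots+z_n^2=1-w^2\}\longrightarrow\C,\qquad(z,w)\mapsto w.$$
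The handles $a$ and $b$ correspond to the critical values $-1$ and $1$. Their cores are the thimbles over the vertical rays going down from these points, and their co-cores are the thimbles over the rays going up. If only the handle $a$ is attached, then its belt sphere and $\Lambda_b$ are the zero sections of two fibers in the positive end. This gives (ii).

The Dehn twist along the zero section of $T^*S^n$ acts on thimbles as the half twist along $[-1,1]$ acts on paths \cite[Lemma 16.13]{Se}. One of the two half twists takes the downward ray at $-1$ to a path which runs below $[-1,1]$ and ends at $1$. This path misses the upward ray at $-1$. So there is a compactly supported symplectomorphism $\tau^0$ which moves the core of $a$ off the co-core of $a$, that is, into $H(\Lambda_b)$. It then moves $H(\Lambda_a)_{\leq c}$ into $H(\Lambda_b)$ for $c\ll0$. Conjugating $\tau^0$ by the Liouville flow gives the same conclusion for every $c$.

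The two homotopies of Lemma \ref{lm:split} combine to a homotopy from $P^0$ to $P$. Moser's theorem gives anchored symplectomorphisms
$$m:P^0\to P,\qquad m_a:H(\Lambda_a)\to E_a,\qquad m_b:H(\Lambda_b)\to E_b.$$
As anchored embeddings into $P$, the maps $m_a$ and $m_b$ are isotopic to the restrictions of $m$. Choose a truncation $K^0\supset m_a^{-1}(K)$, and choose $\tau^0$ for $K^0$. By isotopy extension there are compactly supported symplectomorphisms $\alpha,\beta$ of $P$ with $\alpha m_a=m$ on $K^0$ and $\beta m=m_b$ on $\tau^0(K^0)$. Take $\tau:=\beta m\tau^0m^{-1}\alpha$.
\end{proof}

Let $g=(g_t)_{t\in[0,1]}$ be a contact isotopy of $Y_0$ starting at the identity. We use the same letter for an isotopy and for its time-one map. Fix a function $\chi(s)$ equal to $1$ for $s\leq-1$ and to $0$ for $s\geq0$. Multiply by $\chi$ the homogeneous Hamiltonian which generates $Sg_t^{-1}$, and let $\kappa_g$ be the resulting time-one map. It is supported in $Y_0\times(-\infty,0]$, so it acts on every cobordism with negative end $Y_0$. It depends continuously on the path $g$, and $Sg\circ\kappa_g$ is anchored.

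The next proposition is the main step of the paper. It extends such an anchored map with compact support, at a topological cost which does not depend on $g$.

\begin{prop}\label{prop:extend}
Let $g$ be a contact isotopy of $Y_0$ supported away from $A$, whose time-one map is the identity near $\Sigma(P)$. Then there is a stack $T$ of $P$ with finitely many smoothly trivial cobordisms which has the following property. For every truncation $K$ of $E_a$, the restriction to $K$ of
$$G:=Sg\circ\kappa_g:E_a\to E_a$$
extends to a compactly supported symplectomorphism $\psi$ of $T$. Moreover, $\psi$ is isotopic to the identity through compactly supported diffeomorphisms.
\end{prop}
\begin{proof}
For even $i$ put $(E_i,Z_i):=(E_a,Z_a)$, and for odd $i$ put $(E_i,Z_i):=(E_b,Z_b)$. Write $\Sigma_i:=\Sigma(Z_i)$.

{\em Fragmentation.} The compact sets $A,\Sigma_0,\Sigma_1$ are disjoint. Cutting off contact Hamiltonians over short time intervals, as in \cite{Ba}, we see that $g$ is homotopic with fixed ends to a product of isotopies $d_1\cdots d_r$, where $r$ is even and $d_{i+1}$ is supported away from $A\cup\Sigma_i$. This changes $G$ only by a compactly supported Hamiltonian isotopy, so we may assume that $g$ is this product. From now on $g_i$ denotes the isotopy $d_1\cdots d_i$.

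Set $\Sigma^i:=g_i(\Sigma_i)$. Since $g_{i+1}=g_i$ near $\Sigma_i$, the sets $\Sigma^{i}$ and $\Sigma^{i+1}$ are disjoint. All the $\Sigma^i$ are disjoint from $A$. The assumption on the time-one map gives $\Sigma^r=\Sigma^0=\Sigma_0$ and $\Sigma^{r-1}=\Sigma_1$.

We can arrange that $\Sigma^0,\dots,\Sigma^{r-1}$ are pairwise disjoint. For $i=1,\dots,r-2$ in turn, replace $g_i$ and $g_{i+1}$ by $\epsilon g_i$ and $\epsilon g_{i+1}$, where $\epsilon$ is a small generic contact isotopy supported away from $A\cup\Sigma^{i-1}\cup\Sigma^{i+1}$. This moves $\Sigma^i$ and none of the other sets. Up to homotopy, it multiplies $d_i$ by $g_{i-1}^{-1}\epsilon g_{i-1}$ and $d_{i+2}$ by $g_{i+1}^{-1}\epsilon^{-1}g_{i+1}$, where the conjugations are by time-one maps. These factors are supported away from $A\cup\Sigma_{i-1}$ and $A\cup\Sigma_{i+1}$ respectively, so the support conditions persist.

{\em The stack.} Let $Z^i$ be a copy of $Z_i$ attached to $Y_0$ by means of $g_i$, and set
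$$T:=H(A)*Z^0*\dots*Z^{r-1}.$$
The handles of $H(A)$ occur only once. We have $Z^0=Z^r=Z_a$ and $Z^{r-1}=Z_b$, so $T$ contains $P$ as a sub-stack. The map $Sg_i$ extends to a symplectomorphism from $P$ onto $H(A)*Z^{i-1}*Z^i$, with indices taken modulo $r$. We obtain anchored open embeddings
$$w_i:=Sg_i\circ\kappa_{g_i}:P\to T.$$
Here $w_0$ is the inclusion and $w_r|_{E_a}=G$. They have two further properties:
\begin{itemize}
\item[(a)] $w_i|_{E_i}$ and $w_{i+1}|_{E_i}$ are isotopic through anchored symplectic embeddings, because $d_{i+1}$ is stationary near $\Sigma(E_i)$;
\item[(b)] $w_i|_{H(A)}$ is isotopic to the inclusion, because $g_i$ is stationary near $A$.
\end{itemize}

{\em The extension.} Given $K$, take $\tau$ from Lemma \ref{lm:exchange}. Let $e_i:K\to E_i$ be the inclusion for even $i$, and $\tau|_K$ for odd $i$. By (a) there are compactly supported Hamiltonian diffeomorphisms $\theta_i$ of $T$ with
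$$\theta_iw_{i-1}e_{i-1}=w_ie_{i-1}.$$
Let $\tau_i$ be $w_i\tau w_i^{-1}$ for odd $i$ and $w_i\tau^{-1}w_i^{-1}$ for even $i$, extended to $T$ by the identity. Then $\tau_iw_ie_{i-1}=w_ie_i$. Hence
$$\psi:=\tau_r\theta_r\cdots\tau_1\theta_1$$
satisfies $\psi|_K=w_re_r=G|_K$.

By Lemma \ref{lm:trivial}, $P$ is obtained from $H(A)$ by attaching a smoothly trivial cobordism. So $\tau$ is smoothly isotopic, with compact support, to a diffeomorphism $\tau_*$ supported in $H(A)$. By (b), $\tau_i$ is then isotopic to $\tau_*$ for odd $i$ and to $\tau_*^{-1}$ for even $i$. Since $r$ is even, $\psi$ is smoothly isotopic to the identity.
\end{proof}

\section{Realizable mapping classes}\label{sec:real}

\begin{definition}
Let $(V,J)$ be an almost Weinstein domain. A class in $\Gamma(V,J)$ is {\em realizable} if, for some Weinstein structure on $V$ in the homotopy class of $J$, it contains a symplectomorphism equal to the identity near $\p V$.
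\end{definition}

Lazarev's maximal domains \cite{La2} show that different Weinstein structures can be used together.

\begin{lemma}\label{lm:subgroup}
Any finite set of realizable classes is realized by a single Weinstein structure. In particular, the realizable classes form a subgroup of $\Gamma(V,J)$.
\end{lemma}
\begin{proof}
Consider $k$ Weinstein structures in the class of $J$. By (H6), each is homotopic to a flexible structure on the complement $F$ of a collar of $\p V$, followed by a smoothly trivial cobordism. By (H2) these flexible structures are homotopic. Hence the $i$-th completion is symplectomorphic to $\wh F\cup C_i$, where $\wh F$ is the completion of a fixed structure on $F$ and $C_i$ is smoothly trivial. The identification restricts on $F$ to an embedding isotopic to the inclusion.

After small contact isotopies we can form $C:=C_1*\dots*C_k$. It is smoothly trivial by Lemma \ref{lm:trivial}, so $\wh F\cup C$ is the completion of a Weinstein structure on $V$ in the class of $J$. A compactly supported symplectomorphism of the open subset $\wh F\cup C_i$ extends by the identity. Its mapping class is unchanged, because all the mapping class groups involved are identified with $\Gamma(F)$.
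\end{proof}

Write $V^+:=V\natural D^*S^n$ for the boundary connected sum with the disc cotangent bundle. Let $J^+$ be the extension of $J$ by the standard almost complex structure.

\begin{theorem}\label{thm:stab}
Let $(V,J)$ be an almost Weinstein domain of dimension $2n\geq6$. Every $\varphi\in\Gamma(V,J)$, extended by the identity, is realizable in $(V^+,J^+)$.
\end{theorem}

\begin{remark}
There is no assumption on $\pi_1(V)$ or on the action of $\varphi$ on homology. When $V$ is a ball, the theorem realizes all of $\Gamma(V,J)$ on Weinstein domains diffeomorphic to $D^*S^n$. Certain exotic diffeomorphisms were realized earlier on the standard $T^*S^n$ in \cite{DRE}, and on a symplectic disc with an overtwisted concave end in \cite{CKS}.
\end{remark}

Here is the plan of the proof. Flexibility turns $\varphi$ into a symplectomorphism which acts at infinity by a formally trivial contactomorphism $f$ of $\p V$. We present $\p V$ as Legendrian surgery on an overtwisted manifold, a device used by Conway--Etnyre \cite{CoE} and Lazarev \cite{La2} to construct symplectic caps. On the overtwisted manifold $f$ is contact isotopic to the identity. Proposition \ref{prop:extend} then gives a cobordism above $\p V$ over which $f$ extends with compact support. We begin with the first step.

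\begin{lemma}\label{lm:loop}
Let $\lambda$ be the Liouville form of a flexible Weinstein structure on $V$ in the class of $J$, with contact boundary $(Y,\xi)$ and completion $\wh V$. For $\varphi\in\Gamma(V,J)$ there are a Darboux ball $B\subset Y$, a loop $\xi_t$ of contact structures based at $\xi$, and a smooth isotopy $h_t$ of $\wh V$ starting at the identity, such that:
\begin{enumerate}
\item[(i)] the loop is constant on $B$, and is contractible relative to $B$ among almost contact structures;
\item[(ii)] at infinity, $h_t$ is an $\R$-equivariant lift $\tilde f_t$ of the Gray isotopy $f_t$ of the loop, and $\tilde f_t$ is the identity on $B\times\R$;
\item[(iii)] $\varphi h_1$ is a symplectomorphism of $\wh V$, equal to $Sf_1$ at infinity.
\end{enumerate}
\end{lemma}
\begin{proof}
The forms $d\lambda$ and $\varphi^*d\lambda$ are joined by a path of non-degenerate forms which is constant near $\p V$. By (H2) there is a Weinstein homotopy $\lambda_t$ from $\lambda$ to $\varphi^*\lambda$ for which the loop $\xi_t:=\ker\lambda_t|_Y$ is contractible among almost contact structures.

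Fix $p\in Y$ and a contraction of the loop. The group $GL^+(T_pY)$ acts transitively on the almost contact structures at $p$. So we can make the contraction constant at $p$ by pulling it back by a family of diffeomorphisms supported near $p$. The parametric Darboux theorem then makes the loop constant near $p$, without changing anything at $p$. The contraction can now be made constant on a small ball $B$. These operations change $\xi_t$ by a contractible loop of diffeomorphisms of $Y$. We extend it to a loop of diffeomorphisms of $V$ and change $\lambda_t$ accordingly.

Normalize the contact forms to be constant on $B$, and let $h_t$ be the isotopy given by Moser's theorem. Then (ii) holds, and $(\varphi h_1)^*d\lambda=h_1^*d\lambda_1=d\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stab}]
Choose $\lambda$ by (H1), apply Lemma \ref{lm:loop}, and put $f:=f_1$.

{\em Step 1. An overtwisted manifold below $Y$.} Let $L\subset\Int B$ be a loose Legendrian sphere which is formally isotopic in $B$ to the standard unknot. Contact $(+1)$-surgery along $L$ replaces $\Int B$ by an open set $U$ and produces a contact manifold $Y_0$. There is a Legendrian sphere $\Lambda_a\subset U$ such that $H(\Lambda_a)$ has positive end $Y$ and belt sphere $L$. We may assume that $U$ is overtwisted: apply (H5) in the standard sphere, remove a point, and rescale into $B$. We use contact forms on $Y$ and $Y_0$ which agree on $Y\setminus\Int B=Y_0\setminus U$.

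Form $E_a,E_b,A$ and $P$ as in Section \ref{sec:stack}, with $N_a,N_b\subset U$. The homotopy from $H(\Lambda_a)$ to $E_a$ is supported over $N_a$. Hence the positive end of $E_a$ is again identified with $Y$, tautologically outside $B$. We will need the following smooth property.
\begin{itemize}
\item[($*$)] For $c$ sufficiently large and every $R>0$, there is a smooth embedding of $E_a\setminus(Y_0\times(-\infty,-R])$ into $SY$ which is the identity over $Y\setminus\Int B$ and on $Y\times[c-1,\infty)$.
\end{itemize}
Indeed, relative to its positive end and to the part over $Y\setminus\Int B$, the smooth manifold $E_a\cong H(\Lambda_a)$ depends only on the framed isotopy class of $L$ in $B$. So we may replace $L$ by the standard unknot. That is the belt sphere of the $n$-handle in a cancelling pair, see the proof of \cite[Proposition 2.3]{EGL}. Thus the handle is the upper part of a trivial cobordism over $Y$, and ($*$) follows.

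{\em Step 2. A contact isotopy of $Y_0$.} The link $A$ is loose in $U$, and we claim that $U\setminus A$ is overtwisted. Move $A$ off an overtwisted disc $D\subset U$ by a smooth isotopy. By (H3) the resulting formal link is formally isotopic in $U\setminus D$ to a loose link, and this link is Legendrian isotopic to $A$ in $U$. An ambient contact isotopy therefore carries $D$ into $U\setminus A$.

By Lemma \ref{lm:loop}(i), the loop $\xi_t$, its formal contraction and the isotopy $f_t$ extend to $Y_0$ so as to be constant on $U$. By (H4) the loop can be contracted through loops of contact structures on $Y_0$ which are constant near $A$. Take the Gray isotopies of these loops. Their time-one maps form a contact isotopy $g$ from the identity to $f$. It is supported away from $A$, and it is homotopic to $(f_t)$ with fixed ends through paths of diffeomorphisms of $Y_0$. Since $f$ is the identity on $U$, Proposition \ref{prop:extend} applies and gives $T$ and $G=Sf\circ\kappa_g$.

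{\em Step 3. The Weinstein manifold and the symplectomorphism.} Write $T=E_a\cup_{SY}C$, and replace $E_a$ by $\wh V$:
$$X:=\wh V\cup_{SY}C.$$
By Lemma \ref{lm:trivial}, $C$ consists of the handles of $E_b$ followed by a smoothly trivial cobordism. Up to Weinstein homotopy, the handles of $E_b$ amount to one handle attached along $\Lambda_b$. By Lemma \ref{lm:exchange}(ii) this sphere is isotopic to $L$, and hence formally isotopic to the standard unknot. Therefore $X$ is the completion of a Weinstein structure on $V^+$ in the class of $J^+$, with $V\subset V^+$ embedded in the usual way.

Take $c$ so large that $\varphi h_1$ and $G$ are both equal to $Sf$ on $Y\times[c-1,\infty)$. Let $\psi$ be given by Proposition \ref{prop:extend} for $K=(E_a)_{\leq c+1}$. The sets $X\setminus\wh V_{\leq c}$ and $T\setminus(E_a)_{\leq c}$ are the same subset $C_{>c}$ of $C$. Define
$$\Phi:=\varphi h_1\ \text{ on }\wh V_{\leq c},\qquad\Phi:=\psi\ \text{ on }C_{>c}.$$
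The two maps agree near $Y\times c$. The first maps $\wh V_{\leq c}$ onto the part of $X$ below the hypersurface $Sf(Y\times c)$, and the second maps $C_{>c}$ onto the part above it. So $\Phi$ is a compactly supported symplectomorphism of $X$.

{\em Step 4. The smooth isotopy class.} Multiply by $\chi$ the vector field generating $\tilde f_t^{-1}$, and let $\kappa'_t$ be the resulting isotopy. Set $G':=Sf\circ\kappa'_1$. This diffeomorphism is supported in $(Y\setminus\Int B)\times[-R_0,\infty)$ for some $R_0$. So it can be viewed as a diffeomorphism of $\wh V$ and also of $E_a$.

On $\wh V$, the compactly supported isotopy $(\tilde f_t\kappa'_t)^{-1}h_t$ joins the identity to $G'^{-1}h_1$. On $E_a$, the map $G^{-1}G'=\kappa_g^{-1}\kappa'_1$ is also isotopic to the identity with compact support. To see this, note that $\kappa_g$ and $\kappa'_1$ are time-one maps of vector fields on $SY_0$ which vanish for $s\geq0$ and are $\R$-invariant for $s\leq-1$. By Step 2 the invariant parts generate paths which are homotopic with fixed ends, and the vector fields with a given invariant part form a convex set. Neither isotopy depends on $c$. We take $c$ so large that both are supported below level $c$, that ($*$) holds, and that $\varphi$ is supported below $Sf(Y\times c)$.

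Define diffeomorphisms $\Psi$ of $T$ and $\Phi_0$ of $X$ by the same rule: $G'$ below level $c$, and $\psi$ on $C_{>c}$. Then
$$\Psi=\psi\circ(G^{-1}G'),\qquad\Phi=\varphi\circ\Phi_0\circ(G'^{-1}h_1).$$
By Proposition \ref{prop:extend}, $\Psi$ is isotopic to the identity through diffeomorphisms with compact support in $T\setminus(Y_0\times(-\infty,-R])$, for some $R$. The embedding ($*$), extended by the identity on $C_{>c}$, embeds this set in $X$ and conjugates $\Psi$ to $\Phi_0$. Hence $\Phi_0$ is isotopic to the identity with compact support, and $\Phi$ represents $\varphi$.
\end{proof}

\section{Domains of large genus}\label{sec:genus}

Let $W:=(S^n\times S^n)\setminus\Int D^{2n}$. Following Galatius and Randal-Williams \cite{GRW}, the {\em genus} of $V$ is the largest number of disjoint copies of $W$ in $V$.

\begin{theorem}\label{thm:genus}
Let $(V,J)$ be a simply connected almost Weinstein domain of dimension $2n\geq6$ and genus at least $6$. Then every class in $\Gamma(V,J)$ is realizable. Moreover, each finitely generated subgroup of $\Gamma(V,J)$ is realized by a single Weinstein structure.
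\end{theorem}

We will write every class as a product of two, each of which fixes a copy of $W$. That copy provides the room needed for Theorem \ref{thm:stab}.

We use the following facts from \cite[Sections 4 and 5]{GRW}, which go back to Wall. Let $V$ be simply connected and let $\Fr V$ be its oriented frame bundle. The group $\pi_n(\Fr V)$ classifies immersions $S^n\times D^n\to V$, where the source is framed by its standard embedding in $\R^{2n}$. The intersection form and the self-intersection number $\mu$ make it a quadratic module.
\begin{itemize}
\item Disjoint embeddings of $W$ give orthogonal hyperbolic planes. Conversely, the Whitney trick realizes orthogonal hyperbolic planes by disjoint embeddings of $W$. These can be made disjoint from finitely many given embedded $n$-spheres to which the planes are orthogonal.
\item The kernel of a homomorphism from a sum of $k$ hyperbolic planes to $\Z$ contains a sum of $k-1$ hyperbolic planes. The same then holds for any cyclic target, since such a homomorphism lifts to $\Z$.
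\end{itemize}

Put $\mathcal J:=SO(2n)/U(n)$. This space is simply connected, and $\pi_n(\mathcal J)\cong\pi_{n+1}(SO)$ is cyclic. Expressing $J$ in a frame defines a map $\Fr V\to\mathcal J$, and hence a homomorphism
$$j:\pi_n(\Fr V)\to\pi_n(\mathcal J).$$
Frame $W$ as the plumbing of two framed copies of $S^n\times D^n$, and let $J_W$ be the almost complex structure which is constant in this framing. As in \cite{GRW}, an embedding $e:W\to\Int V$ is {\em admissible} if $e^*J$ is homotopic to $J_W$. This holds exactly when its hyperbolic plane lies in $\ker j$.

\begin{lemma}\label{lm:sphere}
Up to homotopy of almost complex structures, $(W,J_W)$ is obtained from the standard $D^*S^n$ by attaching one $n$-handle.
\end{lemma}
\begin{proof}
The Whitney Lagrangian sphere in a small ball extends to an immersion $D^*S^n\to W$ which pulls $J_W$ back to the standard class. Its zero section has one double point. Let $x_1,x_2\in\ker j$ be the hyperbolic pair of $W$. Taking a connected sum with the immersion $x_1\pm x_2$ does not change the class of the pulled-back structure, and it changes the self-intersection number by $\mu(x_1\pm x_2)=\pm1$. For a suitable sign the result is regularly homotopic to an embedding, in a primitive homology class. The complement of this embedding is a simply connected cobordism with simply connected boundary components. Its homology relative to $\p D^*S^n$ is $\Z$ in degree $n$ and zero otherwise. By \cite{Sm} it consists of one $n$-handle.
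\end{proof}

\begin{lemma}\label{lm:fix}
Let $(V,J)$ be a simply connected almost Weinstein domain. Suppose that $\varphi\in\Gamma(V,J)$ has a representative equal to the identity on the image of an admissible embedding $e$. Then $\varphi$ is realizable.
\end{lemma}
\begin{proof}
Join $e(W)$ to $\p V$ by a framed arc. Its image under $\varphi$ is isotopic to it with fixed ends, except possibly for the framing. The framing can be corrected by composing $\varphi$ with the twist along the sphere $e(\p W)$ given by the generator of $\pi_1(SO(2n))$. This twist is isotopic to the identity in $V$, because the generator extends to a circle action on $W$ which rotates one factor. So we may assume that $V=V_0\natural W$, that $J|_W=J_W$, and that $\varphi$ is supported in $V_0$. The manifolds $V_0$ and $\p V_0$ are simply connected, and $H^k(V_0)=0$ for $k>n$. Hence $V_0$ is almost Weinstein by \cite{Sm}.

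We claim that $\varphi\in\Gamma(V_0,J)$. A homotopy from $\varphi^*J$ to $J$ relative to $\p V$ restricts on $W$ to a loop based at $J_W$. In the framing of $W$, this loop is a map to $\mathcal J$ from the suspension of $W$. The obstruction to making the homotopy constant on the disc $V_0\cap W$ is the restriction of this map to the suspension of $\p W$. It vanishes because the inclusion $\p W\to W\simeq S^n\vee S^n$ is a Whitehead product, whose suspension is null-homotopic.

By Theorem \ref{thm:stab}, $\varphi$ is realized by a Weinstein structure on $V_0\natural D^*S^n$. By Lemma \ref{lm:sphere} and (H1), this structure extends to $V$ in the class of $J$. (Prescribing the structure on a subdomain and filling in the complement by (H1) is the method of \cite[Theorem 4.2]{EGL}.)
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:genus}]
Let $\varphi\in\Gamma(V,J)$. Since the genus is at least $6$, the subgroup $\ker j$ contains five orthogonal hyperbolic planes. Realize the first one by an admissible embedding $e$. Then $\varphi e$ is admissible too. Intersection with the two core spheres of $\varphi e$ defines two homomorphisms from the sum of the other four planes to $\Z$. Their common kernel contains two orthogonal hyperbolic planes. After shrinking $e$ towards its core, we obtain admissible embeddings $e',e''$ which are disjoint from each other and from both $e$ and $\varphi e$.

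View $W\natural W$ as a ball in which two parallel small balls have been replaced by copies of $W$. Exchanging the small balls by translations defines a diffeomorphism $\sigma$ of $W\natural W$. It is the identity near the boundary and interchanges the two parametrized copies of $W$. Extend $e\sqcup e'$ and $\varphi e\sqcup e'$ to embeddings of $W\natural W$ which miss $e''(W)$. Let $\sigma_1$ and $\sigma_2$ be the diffeomorphisms of $V$ obtained by transplanting $\sigma$ along these embeddings. Then $\rho:=\sigma_2^{-1}\sigma_1$ is the identity on $e''(W)$ and satisfies $\rho e=\varphi e$.

We check that $\rho\in\Gamma(V,J)$. Let $J_2$ be an almost complex structure on $W\natural W$ equal to $J_W$ on both copies of $W$. It is unique up to homotopy. The structures $\sigma^*J_2$ and $J_2$ agree near the boundary and on the two copies, and what remains is a sphere with three balls removed. Since $\mathcal J$ is simply connected, they differ by an element $\vartheta\in\pi_{2n}(\mathcal J)$, acting by modification on a ball. Both embeddings of $W\natural W$ pull $J$ back to the class of $J_2$. Hence
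$$\sigma_1^*J=J+\vartheta=\sigma_2^*J$$
as homotopy classes relative to $\p V$. The action of $\pi_{2n}(\mathcal J)$ commutes with orientation preserving diffeomorphisms, so $\rho^*J=\sigma_1^*(J-\vartheta)=J$.

Lemma \ref{lm:fix} now applies to $\rho$, which fixes $e''(W)$, and to $\rho^{-1}\varphi$, which fixes $e(W)$. Both assertions of the theorem follow from Lemma \ref{lm:subgroup}.
\end{proof}

\section{Contact open books and fibered knots}\label{sec:ob}

Let $\delta$ be the Dehn twist of $D^*S^n$. The {\em Hopf plumbings} of $\OB(V,\varphi)$ are the two open books $\OB(V^+,\varphi\delta^{\pm1})$. They are connected sums of $\OB(V,\varphi)$ with open books on $S^{2n+1}$, so the underlying manifold is unchanged.

\begin{theorem}\label{thm:ob}
Consider an open book on a closed connected oriented manifold of dimension $2n+1\geq7$, whose page $V$ has a handle decomposition with indices at most $n$.
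\begin{enumerate}
\item[(i)] If the open book is almost contact, then each of its two Hopf plumbings supports a contact structure.
\item[(ii)] If $V$ is simply connected and has genus at least $6$, then the open book supports a contact structure if and only if it is almost contact.
\end{enumerate}
In both cases the pages can be taken to be Weinstein.
\end{theorem}
\begin{proof}
The necessity in (ii) was recalled in Section 1. Suppose that the monodromy $\varphi$ lies in $\Gamma(V,J)$. The class $\delta$ is realized by the boundary connected sum of a Weinstein structure on $(V,J)$ with the standard $D^*S^n$. By Theorem \ref{thm:stab} and Lemma \ref{lm:subgroup}, the classes $\varphi\delta^{\pm1}$ are realizable. In case (ii), $\varphi$ itself is realizable by Theorem \ref{thm:genus}. Giroux's construction \cite{Gi} gives the contact structures.
\end{proof}

\begin{remark}
Part (ii) is false for $n=2$ in every positive genus. A punctured connected sum of copies of $S^2\times S^2$, with trivial monodromy, defines an almost contact open book. But its page has no Liouville structure, since a Liouville filling of $S^3$ is a ball.
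\end{remark}

On spheres the homotopical condition can be automatic. A {\em simple fibered knot} is an open book on a homotopy $(2n+1)$-sphere whose page $V$ is $(n-1)$-connected and whose binding is a homotopy sphere. Its {\em Milnor number} is the rank of $H_n(V)$.

\begin{cor}
Let $n\geq3$ be odd. Every simple fibered knot with Milnor number at least $14$ supports a contact structure.
\end{cor}
\begin{proof}
By \cite{Sm} the page is built from handles of indices $0$ and $n$. It is parallelizable, and its intersection form is unimodular. A framing splits the projection $\pi_n(\Fr V)\to\pi_n(V)$, and so gives a unimodular quadratic submodule of rank at least $14$. By the classification of such modules by rank and Arf invariant, it contains six orthogonal hyperbolic planes. Thus $V$ has genus at least $6$.

It remains to see that every oriented bundle of rank $2n$ over $S^{2n+1}$ is complex. For $n=3$ we have $\pi_6(SO(6))=0$. For odd $n>3$ we have $\pi_{2n}(SO(2n))=\Z/4$ and $\pi_{2n}(SO(2n+1))=\Z/2$, see \cite{Ke}. The standard contact distribution on $S^{2n+1}$ stabilizes to the non-trivial bundle $TS^{2n+1}$, so it generates $\Z/4$. Hence $\pi_{2n}(U(n))\to\pi_{2n}(SO(2n))$ is onto. Now apply Theorem \ref{thm:ob}(ii).
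\end{proof}

Our argument does not decide whether the plumbing in Theorem \ref{thm:ob}(i) is ever necessary. The extra handle enters through the Dehn twist in Lemma \ref{lm:exchange}, which needs a homologically essential Lagrangian sphere.

\begin{problem}\label{prob:small}
Does Theorem \ref{thm:genus} hold for domains which have small genus or are not simply connected? In particular, is every class in $\Gamma(D^{2n},J)$ realized by a Weinstein structure on the ball?
\end{problem}

We have also not tried to control which contact structure is obtained.

\begin{problem}
Which almost contact open books support tight contact structures?
\end{problem}

\end{document}
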